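# Asymptotics for the reconstruction error in the planted matching problem

Claude

*Autonomous unpublished manuscript*

**Summary.** A perfect matching is hidden in a bipartite graph whose edge weights have one law on the matching and another law off it. We determine the limit of the smallest possible reconstruction error, on sparse and on dense graphs, and show that belief propagation attains it. We then find the behaviour of this limit at the recovery threshold. For exponential weights of parameter $4-\varepsilon$, it is equivalent to $C\varepsilon^{-3/2}e^{-2\pi/\sqrt\varepsilon}$ as $\varepsilon\to0$. A law of the same form holds for general non-degenerate weights. This establishes the critical behaviour predicted by Semerjian, Sicuro and Zdeborová, for which Ding, Wu, Xu and Yang had obtained $\exp\{-\Theta(\varepsilon^{-1/2})\}$ in the exponential case.

**Keywords.** Planted matching, belief propagation, branching random walk, infinite-order phase transition.

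**Mathematics Subject Classification.** 60J80, 05C80, 62F15.

## 1. Introduction

The planted matching problem was introduced by Chertkov et al. [6] as a model for particle tracking. Here is its best-known instance.

**Example 1.1.** Choose a perfect matching $M^*$ of the complete bipartite graph $K_{n,n}$ uniformly at random. Give its edges exponential weights of mean $1/\lambda$, and all other edges exponential weights of mean $n$, independently. An observer sees the weights and proposes a set of edges $\widehat M$. Let
$$
\mathrm{err}_n:=\min_{\widehat M}\frac1n\,\mathbf E\,|\widehat M\,\triangle\,M^*|. \tag{1.1}
$$

Moharrami, Moore and Xu [12] computed the limiting error of one estimator, the minimum weight matching, and showed that it vanishes exactly when $\lambda\ge4$. Semerjian, Sicuro and Zdeborová [15] used the cavity method to predict the optimal error for general weights. They also argued that the transition is of infinite order. For the minimum weight matching with $\lambda=4-\varepsilon$, their non-rigorous computation gives an error of the form $\varepsilon^{-3/2}e^{-2\pi/\sqrt\varepsilon}$. Ding, Wu, Xu and Yang [7] proved that for small $\varepsilon$ and large $n$,
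$$
e^{-c_1/\sqrt\varepsilon}\le \mathrm{err}_n\le e^{-c_2/\sqrt\varepsilon},
$$
with non-matching constants.

Theorems 1.2 and 1.3 below show that $\lim_n\mathrm{err}_n$ exists for every $\lambda$, and that for some $C\in(0,\infty)$,
$$
\lim_{n\to\infty}\mathrm{err}_n\;\sim\;\frac{C}{(4-\lambda)^{3/2}}\exp\Big(-\frac{2\pi}{(4-\lambda)^{1/2}}\Big),\qquad\lambda\uparrow4. \qquad\square
$$

We now describe the general model. Let $\kappa$ be a uniform permutation of $\{1,\dots,n\}$, and let $M^*:=\{(i,\kappa(i))\}$. Given $\kappa$, the observations $W_{ij}$ are independent, with law $\mathcal P_n$ on $M^*$ and law $\mathcal Q_n$ elsewhere, where $\mathcal P_n\ll\mathcal Q_n$. Sparse graphs are included by treating "no edge" as a possible observation. The matrix
$$
A_{ij}:=\frac1n\,\frac{d\mathcal P_n}{d\mathcal Q_n}(W_{ij})
$$
is a sufficient statistic. We write $p_{ij}:=\mathbf P\{\kappa(i)=j\mid A\}$, and define $\mathrm{err}_n$ by (1.1). Our standing assumption concerns a planted entry $X_n:=A_{1\kappa(1)}$:
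$$
X_n\to X\ \text{ in law},\qquad 0<X<\infty\ \text{ a.s.} \tag{1.2}
$$
Put $B:=\mathbf E(X^{-1/2})\in(0,\infty]$. In Example 1.1, $X$ is uniform on $(0,\lambda)$ and $B=2/\sqrt\lambda$.

Consider the following equation for the law of a random variable $S\ge0$, independent of $X$:
$$
-\log\mathbf E(e^{-uS})=\mathbf E\Big[\frac SX\big(1-e^{-uX/S}\big)\Big],\qquad u\ge0. \tag{1.3}
$$
The integrand is $0$ when $S=0$. This is a form of the cavity equation of [15]; see (2.4).

**Theorem 1.2.** *Assume (1.2). Equation (1.3) has a non-zero solution if and only if $B>1$, and this solution is unique. Let $S,S'$ be independent copies of it, independent of $X$, with $S=S'=0$ if $B\le1$. Then $p_{1\kappa(1)}$ converges in law to $X/(X+SS')$, and*
$$
\lim_{n\to\infty}\mathrm{err}_n=\mathcal R:=\mathbf E\min\Big\{1,\frac{SS'}X\Big\}. \tag{1.4}
$$
*Moreover, for every $\delta>0$, a bounded number of iterations of belief propagation on a sparse subgraph produces $(\hat p_{ij})$ with $\limsup_n\frac1n\mathbf E\sum_{i,j}(\hat p_{ij}-p_{ij})^2\le\delta$.*

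Let $\sigma^2$ denote the variance of $\log X$ under the probability $B^{-1}X^{-1/2}\,d\mathbf P$. Our main result is the following.

**Theorem 1.3.** *Let the law of $X$ vary in such a way that $B\downarrow1$, while*
$$
\mathbf E(X^{-1/2-\eta})\le C_0,\qquad \sigma\ge1/C_0, \tag{1.5}
$$
*for fixed $\eta>0$ and $C_0<\infty$. Then*
$$
\mathcal R\asymp(\log B)^{-3/2}\exp\Big(-\frac{\pi\sigma}{(8\log B)^{1/2}}\Big), \tag{1.6}
$$
*with constants depending only on $\eta$ and $C_0$. Suppose in addition that $X\to X_c$ in law, where $\log X_c$ is finite and not concentrated on an arithmetic progression. Then the ratio of the two sides of (1.6) converges to a constant in $(0,\infty)$ that depends only on the law of $X_c$.*

**Example 1.1** (continuation). Here $\sigma=2$ and $\log B=\frac\varepsilon8(1+O(\varepsilon))$, which gives the stated equivalent. $\square$

**Example 1.4.** Let each edge outside $M^*$ be present with probability $d/n$, where $d>1$. Let the weights be $N(\mu,1)$ on $M^*$ and $N(0,1)$ elsewhere. Then $\sigma=\mu$ and $8\log B=\mu_c^2-\mu^2$, with $\mu_c:=2(\log d)^{1/2}$. Hence
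$$
\mathcal R\sim C(\mu_c-\mu)^{-3/2}\exp\{-\pi\mu/(\mu_c^2-\mu^2)^{1/2}\},\qquad \mu\uparrow\mu_c. \qquad\square
$$

**Example 1.5.** The condition on $\sigma$ cannot be dropped. If the graph of Example 1.4 carries no weights, then $X=1/d$. We show at the end of Section 2 that $\mathcal R\asymp(d-1)^2$ as $d\downarrow1$. $\square$

The threshold $B=1$ was predicted in [15] and proved in [7]. What is new here, to our knowledge, is the value of the optimal error for $B>1$, the optimality of belief propagation, and Theorem 1.3.

The idea behind Theorem 1.3 comes from the work of Gantert, Hu and Shi [8] on killed branching random walks. A change of probability turns sums over particles into expectations for a single walk. The relevant particles stay in a strip, whose width $L$ makes the confinement cost $\pi^2\sigma^2/(2L^2)$ equal to the small rate of growth. As observed in [15], the log-likelihoods of paths that alternate between $M^*$ and its complement form a branching random walk. Its rate of growth is $\log B$ per edge, so $L=\pi\sigma/(2\log B)^{1/2}$, and (1.6) says that $\mathcal R\asymp L^3e^{-L/2}$.

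To reach this precision, we replace the small deviation estimate of [8] by the exact ground state of the strip, in the spirit of [2], [3], [5]. Another application of [8] to an infinite-order transition appears in [14].

For Theorem 1.2, revealing $M^*$ outside a large ball gives no useful lower bound, because it determines $M^*$ inside. We first hide a small fraction of $M^*$, at a small cost in information. The posterior then becomes a monomer–dimer measure [9]. Monomers serve as a regularization in [4], and arise for planted partial matchings in [16]. We also use Montanari's pinning argument [13], and Krasnosel'skii's method for concave monotone maps [10]; see [17] for a related uniqueness proof.

Section 2 studies equation (1.3). Sections 3 and 4 contain the upper and lower bounds for Theorem 1.2. Theorem 1.3 is proved in Section 5, apart from the convergence of the prefactor, which is left to the appendix.

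## 2. A recursion in distribution

We identify the law of a non-negative random variable with its restriction to $(0,\infty)$. Let $\mathscr S$ be the set of measures on $(0,\infty)$ whose mass $|\nu|$ and first moment are both at most $1$. For $\nu\in\mathscr S$, define a measure $\mathcal L\nu$ by
$$
\mathcal L\nu(f):=\int\mathbf E\Big[\frac yX\,f\Big(\frac Xy\Big)\Big]\nu(dy). \tag{2.1}
$$
Its first moment is $|\nu|$.

For a measure $\Lambda$ with finite first moment, let $\Pi(\Lambda)$ be the law of the sum of the points of a Poisson process of intensity $\Lambda$. Then $\mathcal T:=\Pi\circ\mathcal L$ maps $\mathscr S$ into itself, and the solutions of (1.3) are its fixed points. The Laplace exponent of $\mathcal T\nu$ is the right-hand side of (1.3), so $\mathcal T$ is continuous for convergence in law.

Let $f_c(y):=\min\{y,c\}$. Write $\nu\preceq\nu'$ if $\nu(f_c)\le\nu'(f_c)$ for all $c>0$. This inequality extends to all continuous non-decreasing concave functions vanishing at $0$, since they are mixtures of the $f_c$, $0<c\le\infty$.

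**Lemma 2.1.** *The maps $\mathcal L$ and $\Pi$ preserve $\preceq$. If $\Lambda\ne0$, then $u\mapsto\Pi(u\Lambda)(f_c)$ is strictly concave. In particular, $\mathcal T(\theta\nu)\succeq\theta\,\mathcal T\nu$ for $0\le\theta\le1$.*

*Proof.* The claim for $\mathcal L$ follows from
$$
\mathcal L\nu(f_c)=\int\mathbf E\min\{1,cy/X\}\,\nu(dy). \tag{2.2}
$$
Let $\Lambda_u:=(1-u)\Lambda_0+u\Lambda_1$, and let $Y_u$ have law $\Pi(\Lambda_u)$. The differentiation formula for Poisson processes ([11], Chapter 19) gives
$$
\frac d{du}\mathbf Ef_c(Y_u)=\int\mathbf E\min\{y,(c-Y_u)_+\}\,(\Lambda_1-\Lambda_0)(dy).
$$
For infinite intensities, remove the points below $\delta$ and let $\delta\to0$ in the integrated formula. The derivative is non-negative if $\Lambda_0\preceq\Lambda_1$.

If $\Lambda_0=0$ and $\Lambda_1=\Lambda$, we may take $(Y_u)$ to be a subordinator without drift. For $u<u'$ we have $\mathbf P\{Y_u<c<Y_{u'}\}>0$, so the derivative is strictly decreasing. $\square$

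The largest element of $\mathscr S$ is $\delta_1$. Hence $\nu_r:=\mathcal T^r\delta_1$ decreases. Being tight, it converges in law to a fixed point $\nu_*$. By monotonicity,
$$
\nu\in\mathscr S\ \text{ and }\ \mathcal T\nu\succeq\nu\quad\Longrightarrow\quad\nu_*\succeq\nu. \tag{2.3}
$$
From now on, $S$ and $S'$ have law $\nu_*$, and $\Lambda:=\mathcal L\nu_*$. Note that $\mathbf E(S)=\mathbf P\{S>0\}\le1$.

The measure $y\Lambda(dy)$ is the law of $X/S'$ on $\{S'>0\}$. Mecke's formula therefore shows that, for $f\ge0$ with $f(0)=0$,
$$
\mathbf E[Sf(1/S)]=\mathbf Ef(R),\qquad R:=\frac{S'}{X+SS'}. \tag{2.4}
$$
So $S$ has the law of $\sum_kx_kR_k$, where $(x_k)$ is a Poisson process of intensity $x^{-1}\mathbf P\{X\in dx\}$ and the $R_k$ are independent copies of $R$.

**Lemma 2.2.** *We have $\nu_*\ne0$ if and only if $B>1$.*

*Proof.* Suppose $\nu_*\neq0$ and $B<\infty$, and write $S=\sum_ky_k$, where $(y_k)$ is Poisson of intensity $\Lambda$. By (2.1),
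$$
B\,\mathbf E(S^{1/2})=\mathbf E\sum_ky_k^{1/2}>\mathbf E(S^{1/2}),
$$
so $B>1$.

For the converse, we confine the walk to a strip. Choose $K$ so large that the function
$$
z(\omega):=\mathbf E[X^{-1/2+i\omega};\,|\log X|\le K]
$$
satisfies $z(0)>1$. Fix $0<\omega\le\pi/(4K)$ with $|z|>1$, where $z:=z(\omega)$. Write $z=|z|e^{2i\omega v_0}$ with $|2v_0|\le K$. Let $w(v):=\cos\omega(v-v_0)$ for $|v-v_0|\le\pi/(2\omega)$, and $w(v):=0$ otherwise.

Put $\rho(dy):=y^{-3/2}w(\log y)\,dy$. The measure $\mathcal L\rho$ has the same form, with $w(v)$ replaced by $\mathbf E[X^{-1/2}w(\log X-v)]$. If $w(v)>0$ and $|\log X|\le K$, then $|\log X-v-v_0|\le3\pi/(2\omega)$, so $w(\log X-v)\ge\cos\omega(\log X-v-v_0)$. Consequently $\mathcal L\rho\ge|z|\rho$.

Keeping only the event that the Poisson process has one point, we obtain, for small $\theta>0$,
$$
\mathcal T(\theta\rho)\succeq e^{-\theta|z||\rho|}\,\theta|z|\rho\succeq\theta\rho .
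$$
Now apply (2.3). $\square$

**Lemma 2.3.** *Assume $\nu_*\neq0$, and let $0<\theta<1$. For every $\tau<1$ close enough to $1$, the following holds. If $\rho_r\in\mathscr S$ satisfy $\rho_{r+1}\succeq\tau\mathcal T\rho_r$ for all $r\ge0$, and $\rho_0\succeq q\nu_*$ for some $q>0$, then $\rho_r\succeq\theta\nu_*$ for all large $r$.*

*Proof.* Let $\alpha_1:=\mathcal T(\theta\nu_*)$ and $\alpha_2:=\mathcal T\alpha_1$. By Lemma 2.1, $\alpha_1(f_c)>\theta\nu_*(f_c)$ for all $c$, and $\alpha_2\succeq\alpha_1$. The continuous function $c\mapsto\alpha_2(f_c)/\nu_*(f_c)$ thus exceeds $\theta$ on $(0,\infty)$.

Its limit at $0$ is the ratio of the masses, and its limit at $\infty$ is the ratio of the first moments. Both limits are at least
$$
\frac{|\alpha_1|}{|\nu_*|}=\frac{1-e^{-\theta|\Lambda|}}{1-e^{-|\Lambda|}}>\theta .
$$
Hence $\alpha_2\succeq(1+\gamma)\theta\nu_*$ for some $\gamma>0$. By Lemma 2.1 again, $\mathcal T^2(\theta'\nu_*)\succeq(1+\gamma)\theta'\nu_*$ for all $\theta'\le\theta$.

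For such $\theta'$, the bound $\rho_r\succeq\theta'\nu_*$ implies $\rho_{r+2}\succeq\tau^2(1+\gamma)\theta'\nu_*$. Take $\tau^2(1+\gamma)>1$, and iterate from $\rho_0\succeq q\nu_*$ and $\rho_1\succeq\tau q\nu_*$. $\square$

Any non-zero fixed point $\nu$ satisfies $\nu(f_c)\ge\nu(f_1)\min\{1,c\}\ge\nu(f_1)\nu_*(f_c)$. Lemma 2.3 and (2.3) then give $\nu=\nu_*$. This proves the assertions of Theorem 1.2 about equation (1.3).

*Proof for Example 1.5.* Let $X=1/d$ with $d>1$. The number $p:=|\nu_*|$ solves $p=1-e^{-dp}$, and $\mathcal R\le p^2\sim4(d-1)^2$.

Let $x:=d^{-1/2}$, and let $\theta>0$ solve $\theta=1-e^{-\theta\sqrt d}$. Since $\mathcal L\delta_x=\sqrt d\,\delta_x$, we have $\mathcal T(\theta\delta_x)\succeq\theta\delta_x$. By (2.3), $\mathcal R\ge\theta^2\sim(d-1)^2$. $\square$

## 3. Proof of Theorem 1.2: the upper bound

Let $(e_j)$ be the standard basis of $\mathbb R^n$, and let $p_i:=(p_{ij})_j$. For a random vector $Y$, put $\|Y\|^2:=\mathbf E\sum_jY_j^2$. Define
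$$
\mathcal E_n:=\|e_{\kappa(1)}-p_1\|^2,\qquad\mathcal E:=\mathbf E\Big(\frac{SS'}{X+SS'}\Big).
$$
The main task is to show that $\mathcal E_n\to\mathcal E$. In this section we prove
$$
\limsup_{n\to\infty}\mathcal E_n\le\mathcal E. \tag{3.1}
$$

Fix a continuous function $\chi:[0,\infty)\to[0,1)$ with compact support in $(0,\infty)$, and put $q:=1-\mathbf E\chi(X)>0$. We can make $q$ as small as we wish. Keep each entry $A_e$ independently with probability $\chi(A_e)$, and replace it by $0$ otherwise. Call the resulting matrix $A'$.

On $(0,\infty)$, an unplanted entry of $A'$ has law
$$
\frac{\chi(x)}{nx}\,\mathbf P\{X_n\in dx\}. \tag{3.2}
$$
Let
$$
q_n:=\frac{1-\mathbf E\chi(X_n)}{1-n^{-1}\mathbf E[\chi(X_n)/X_n]}\;\longrightarrow\;q .
$$
For large $n$, declare each planted edge $e$ with $A'_e>0$ *visible*, independently, with probability $1-q_n/(nA'_e)$. Let $V\subset M^*$ be the set of visible edges.

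With this choice, a planted edge fails to be visible with probability $q_n$. Given this failure, its entry in $A'$ has exactly the law of an unplanted entry. Let $\xi_i:=e_{\kappa(i)}$ if $(i,\kappa(i))\in V$, and $\xi_i:=0$ otherwise. Then $\|\xi_i-e_{\kappa(i)}\|^2=q_n$.

For use in Section 4, we allow some rows to be removed. Let $0<\tau\le1$ and $m:=\lfloor\tau n\rfloor$. Let $J$ be a deterministic set of $n-m$ rows. Delete the rows in $J$ and the columns in $\kappa(J)$. Let $G$ be the bipartite graph of the remaining non-zero entries of $A'$. Give it the weights $x_e:=A'_e/\tau$, and mark the edges of $V$.

Given $\kappa$, unmarked edges are present independently with probability $O(1/n)$, and their weights are described by (3.2). The usual breadth-first exploration shows that a ball of fixed radius around a row $i\notin J$ converges in law to the corresponding ball in the following tree. We write $X_\tau:=X/\tau$.

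- Each vertex is joined to children by unmarked edges, whose weights form a Poisson process of intensity $f\mapsto\mathbf E[\chi(X)f(X_\tau)/X_\tau]$.
- Each vertex that is not joined to its parent by a marked edge has, with probability $1-q$, one further child along a marked edge. The weight of this edge has the sub-probability law $f\mapsto\mathbf E[\chi(X)f(X_\tau)]$.

Fix $r\ge1$, and let $o$ be the root. Belief propagation is the recursion
$$
\Sigma_v:=q+\sum_{w\text{ child of }v}\frac{x_{vw}}{\Sigma_w}\quad(|v|<r),\qquad\hat p_w:=\frac{x_{ow}}{\Sigma_o\Sigma_w}\quad(|w|=1). \tag{3.3}
$$
We use two boundary conditions at $|v|=r$. The *free* one is $\Sigma_v:=1$. The *informed* one is $\Sigma_v:=\infty$ if $v$ has a marked edge to a child, and $\Sigma_v:=q$ otherwise.

Let $S_0:=1$ in the free case and $S_0:=q$ in the informed case. Let $S_{j+1}-q$ have law $\Pi(\Lambda_j)$, where
$$
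\Lambda_j(f):=\mathbf E\Big[\chi(X)\frac{S_j}{X_\tau}f\Big(\frac{X_\tau}{S_j}\Big)\Big]. \tag{3.4}
$$

**Lemma 3.1.** *Let $\xi$ be the indicator vector of the marked edge at the root, with $\xi=0$ if there is none. For either boundary condition, the value of $\hat p$ on this edge has the sub-probability law*
$$
f\mapsto\mathbf E\Big[\chi(X)f\Big(\frac{X_\tau}{X_\tau+S_rS'_{r-1}}\Big)\Big],
$$
*where $X$, $S_r$ and the copy $S'_{r-1}$ of $S_{r-1}$ are independent. Moreover,*
$$
\|\xi-\hat p\|^2=\mathbf E\Big[\chi(X)\frac{S_rS'_{r-1}}{X_\tau+S_rS'_{r-1}}\Big]. \tag{3.5}
$$

*Proof.* Consider a vertex $v$ with $|v|=r-j$. We claim that $\Sigma_v$ has the law of $S_j$ if the edge to its parent is marked. Otherwise, we claim it has the law of a variable $T_j$ such that
$$
\mathbf E[f(T_j);\,T_j<\infty]=\mathbf E[S_jf(S_j)].
$$
Both claims hold for $j=0$. Assume them for $j$, and take $|v|=r-j-1$.

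The non-zero terms $x_{vw}/\Sigma_w$ coming from unmarked edges form a Poisson process $\mathcal N$ of intensity $\Lambda_j$. This gives the first claim. If the edge from $v$ to its parent is not marked, there is one further term with law $y\Lambda_j(dy)$, absent with probability $q$. Call the enlarged process $\mathcal N^+$. By Mecke's formula, for any functional $H\ge0$,
$$
\mathbf E\,H(\mathcal N^+)=\mathbf E\Big[\Big(q+\sum_{y\in\mathcal N}y\Big)H(\mathcal N)\Big]. \tag{3.6}
$$
This gives the second claim. The law of $\hat p$ on the marked edge follows.

Applying (3.6) at the root, and Mecke's formula once more, we get
$$
\|\hat p\|^2=\int\mathbf E\Big(\frac{y}{S_r+y}\Big)\,y\Lambda_{r-1}(dy)=\mathbf E\langle\xi,\hat p\rangle .
$$
Thus $\|\xi-\hat p\|^2=1-q-\mathbf E\langle\xi,\hat p\rangle$, which is (3.5). $\square$

Take $\tau=1$ and the free boundary condition. For each row $i$, compute $\hat p_i$ by (3.3) on the ball of radius $r$ around $i$, with $\hat p_i:=0$ if this ball is not a tree. This estimator depends only on $A'$.

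As $q\to0$, the Laplace exponents show, by induction on $r$, that the law of $S_r$ converges to $\nu_r$. Since $\nu_r\to\nu_*$, Lemma 3.1 yields
$$
\limsup_{r\to\infty}\,\limsup_{q\to0}\,\limsup_{n\to\infty}\|e_{\kappa(1)}-\hat p_1\|^2\le\mathcal E. \tag{3.7}
$$
Given $A$, the matrix $A'$ is independent of $\kappa$. Therefore
$$
\|e_{\kappa(1)}-\hat p_1\|^2=\mathcal E_n+\|\hat p_1-p_1\|^2, \tag{3.8}
$$
and (3.1) follows. $\square$

## 4. Proof of Theorem 1.2: the lower bound

We now prove
$$
\liminf_{n\to\infty}\mathcal E_n\ge\mathcal E. \tag{4.1}
$$
We may assume that $\nu_*\ne0$. For a $\sigma$-field $\mathcal G$, write $\Delta(Y\mid\mathcal G):=\|Y-\mathbf E(Y\mid\mathcal G)\|$. This quantity decreases when $\mathcal G$ increases, and it is $1$-Lipschitz in $Y$. Let $h(q):=-q\log q-(1-q)\log(1-q)$.

The first lemma shows that little is lost in passing from $A$ to $A'$, provided a few rows are revealed.

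**Lemma 4.1.** *Let $0<\tau<1$. For large $n$, there is $i\le n-m$ such that, with $\mathcal G:=\sigma(A',\xi_1,\dots,\xi_{i-1})$,*
$$
\mathcal E_n^{1/2}\ge\Delta(\xi_i\mid\mathcal G)-q_n^{1/2}-2\Big(\frac{h(q_n)}{1-\tau}\Big)^{1/2}.
$$

*Proof.* Let $U$ be the set of rows and columns not covered by $V$. In $A'$, invisible planted entries have the same law as unplanted ones. So, given $(A',V)$, the set $M^*\setminus V$ is a uniform perfect matching of $U$.

Given $(A',V,M^*)$, the matrix $A$ agrees with $A'$ where $A'>0$. Its other entries are independent, and the law of each depends only on whether it belongs to $M^*\setminus V$. Hence the law of $A$ given $(A',V)$ depends only on $(A',U)$.

Each vertex belongs to $U$ with probability $q_n$. In terms of mutual information and entropy,
$$
\sum_{i=1}^nI(\xi_i;A\mid A',\xi_1,\dots,\xi_{i-1})=I(V;A\mid A')\le H(U)\le2n\,h(q_n).
$$
One of the first $n-m$ terms is therefore at most $2h(q_n)/(1-\tau)$. For this $i$, let $\mathcal G^+:=\mathcal G\vee\sigma(A)$. Pinsker's inequality gives
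$$
\|\mathbf E(\xi_i\mid\mathcal G^+)-\mathbf E(\xi_i\mid\mathcal G)\|^2\le\frac{4h(q_n)}{1-\tau}.
$$
It remains to note that $\mathcal E_n^{1/2}\ge\Delta(e_{\kappa(i)}\mid\mathcal G^+)\ge\Delta(\xi_i\mid\mathcal G^+)-q_n^{1/2}$. $\square$

**Lemma 4.2.** *With $i$ and $\mathcal G$ as above, and for every $r\ge1$, the quantity $\liminf_n\Delta(\xi_i\mid\mathcal G)^2$ is at least the right-hand side of (3.5) for the informed boundary condition.*

*Proof.* Choose a set $J$ of $n-m$ rows that contains $1,\dots,i-1$ but not $i$. Reveal $\kappa(j)$ and $\xi_j$ for $j\in J$, and form the graph $G$ of Section 3.

For a planted edge, the measure $\mathbf P\{\text{visible},\,A'_e\in dx\}$ has density $nx-q_n$ with respect to (3.2). By Bayes' formula, the conditional probability that $V\cap G$ equals a given matching $\mathfrak m$ of $G$ is proportional to
$$
k!\,q_n^k\prod_{e\in\mathfrak m}(nA'_e-q_n),\qquad k:=m-|\mathfrak m|. \tag{4.2}
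$$
Here $k!$ counts the completions of $\mathfrak m$ to a perfect matching.

Reveal also which edges belong to $V$, among those with no endpoint within distance $r-1$ of $i$. With probability tending to $1$, the other edges form a tree of depth at most $r$, whose size is tight.

The true value of $k$ is binomial with parameters $m$ and $q_n$. Hence $k=(q\tau+o(1))n$ in probability, uniformly over the matchings that remain possible. Adding an edge $e$ to such a matching multiplies (4.2) by
$$
\frac{nA'_e-q_n}{q_nk}=(1+o(1))\frac{x_e}{q^2}.
$$
The conditional law is thus within $o(1)$, in total variation, of the monomer–dimer measure on this tree with edge weights $x_e$ and monomer weight $q$. Vertices of depth $r$ that are covered by a revealed edge are removed.

Let $\Sigma_v$ be the partition function of the subtree at $v$, divided by that of the same subtree without $v$. Splitting according to the partner of $v$ gives (3.3) with the informed boundary condition. The marginals at the root are the $\hat p_w$.

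Revealing information only decreases $\Delta$. We conclude by local convergence and Lemma 3.1. $\square$

*Proof of (4.1).* Fix $\theta<1$, and take $\tau$ as in Lemma 2.3. Let $\rho_j$ be the law of $S_j$ in the informed case. Then $\rho_j\in\mathscr S$, and $\rho_0=\delta_q\succeq q\nu_*$.

Let $\mathcal L_\tau$ be the map (2.1) with $X_\tau$ in place of $X$. The positive measure $\mathcal L_\tau\rho_j-\Lambda_j$ has first moment $q$, so Jensen's inequality gives $\rho_{j+1}\succeq\Pi(\mathcal L_\tau\rho_j)$. By (2.2), $\mathcal L_\tau\rho_j\succeq\tau\mathcal L\rho_j$. Hence $\rho_{j+1}\succeq\tau\mathcal T\rho_j$, and Lemma 2.3 shows that $\rho_j\succeq\theta\nu_*$ for large $j$.

The function $yy'/(X+yy')$ is increasing and concave in each of $y,y'$, and vanishes when either is $0$. For large $r$, the right-hand side of (3.5) is therefore at least $\tau\theta^2\mathcal E-q$. By Lemmas 4.1 and 4.2,
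$$
\liminf_{n\to\infty}\mathcal E_n^{1/2}\ge(\tau\theta^2\mathcal E-q)_+^{1/2}-q^{1/2}-2\Big(\frac{h(q)}{1-\tau}\Big)^{1/2}.
$$
Letting $q\to0$, then $\tau\to1$, then $\theta\to1$, we obtain (4.1). $\square$

*End of the proof of Theorem 1.2.* By (3.7), (3.8) and (4.1), $\|\hat p_1-p_1\|$ tends to $0$ in the iterated limit of (3.7). This is the assertion about belief propagation. Together with Lemma 3.1, it also shows that $p_{1\kappa(1)}\to X/(X+SS')$ in law.

The optimal $\widehat M$ consists of the edges with $p_{ij}>\frac12$. Thus
$$
\mathrm{err}_n=\mathbf E\sum_j\min\{p_{1j},1-p_{1j}\}=\mathbf E\min\Big\{1,\frac{1-p_{1\kappa(1)}}{p_{1\kappa(1)}}\Big\},
$$
and (1.4) follows. $\square$

## 5. Proof of Theorem 1.3

We may assume that $\eta\le\frac1{10}$. Throughout, $B-1>0$ is small, and $c,C$ denote positive constants depending only on $\eta$ and $C_0$. For $|\operatorname{Re}s-\frac12|\le\eta$, let
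$$
a(s):=\mathbf E(X^{s-1}),\qquad M(s):=\mathbf E(S^s).
$$
By (1.5), $|a(s)|\le C$, and $a(\frac12)=B$. Formula (2.1) gives the many-to-one identity $\int y^s\Lambda(dy)=a(s)M(1-s)$.

Put
$$
\Psi(u):=-\log\mathbf E(e^{-uS})=\int(1-e^{-uy})\Lambda(dy),\qquad\Phi:=\Psi-1+e^{-\Psi}\ge0 .
$$
We have $y^s=c_s\int_0^\infty(1-e^{-uy})u^{-1-s}du$, where $c_s:=s/\Gamma(1-s)$. Therefore
$$
a(s)M(1-s)-M(s)=D(s):=c_s\int_0^\infty\Phi(u)\,u^{-1-s}\,du. \tag{5.1}
$$
The left-hand side is the linear part of the recursion, and $D$ measures the interaction between paths. The first lemma shows that this interaction takes place at a single scale.

Let $s_1:=\frac12-\frac\eta2$. Define $t>0$ by $M(s_1)=t^{s_1}$, and put $F(v):=e^{v/2}\Phi(e^{-v}/t)$. Then
$$
D(\tfrac12+z)=c_{1/2+z}\,t^{1/2+z}\int_{\mathbb R}F(v)e^{zv}\,dv. \tag{5.2}
$$

**Lemma 5.1.** *As $B\downarrow1$, we have $t\to0$. Moreover, $0\le F(v)\le Ce^{-\eta|v|}$ and $\int F\ge c$.*

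*Proof.* Take $s=\frac12$ in (5.1). Since $\Phi$ is non-decreasing and $M(\frac12)\le1$, we get $\Phi(1)\le C(B-1)$. So $S\to0$ in probability. As $\mathbf E(S)\le1$, this implies $t\to0$.

For real $s$ we have $D(1-s)\ge0$, that is, $M(1-s)\le a(1-s)M(s)$. With $s_2:=\frac12-\eta$, Jensen's inequality gives
$$
\Psi(u)\le u^{s_2}\int y^{s_2}\Lambda(dy)\le Cu^{s_2}M(s_2)\le C(ut)^{s_2}.
$$
The bound on $F$ now follows from $\Phi\le\min\{\Psi,\Psi^2\}$.

Combining (5.1) at $s_1$ and at $1-s_1$, we find
$$
[a(s_1)a(1-s_1)-1]\,t^{s_1}=D(s_1)+a(s_1)D(1-s_1).
$$
Let $Y,Y'$ be independent, with the law of $\log X$ under $B^{-1}X^{-1/2}d\mathbf P$. Then
$$
a(s_1)a(1-s_1)=B^2\,\mathbf E\cosh\big(\tfrac\eta2(Y-Y')\big)\ge1+\tfrac14\eta^2\sigma^2 .
$$
By (5.2), $D(1-s_1)\le Ct^{1-s_1}=o(t^{s_1})$. Hence $\int F(v)e^{-\eta v/2}dv\ge c$. In view of the upper bound on $F$, this yields $\int F\ge c$. $\square$

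We now move to the line $s=\frac12+i\omega$, and write $\hat a(\omega)$, $\hat M(\omega)$, $\hat D(\omega)$ for the values there. Equation (5.1) becomes
$$
\hat a\,\overline{\hat M}-\hat M=\hat D. \tag{5.3}
$$
Fix a small constant $\omega_1>0$. For $|\omega|\le\omega_1$, write $\hat a=|\hat a|e^{2i\vartheta}$, where $\vartheta$ is smooth and odd. The function $\log|\hat a|$ is even, has uniformly bounded derivatives of each order, and equals $\log B-\frac12\sigma^2\omega^2+O(\omega^4)$. It therefore has a unique zero $\omega_0\in(0,\omega_1)$, and
$$
\omega_0=\frac{(2\log B)^{1/2}}\sigma\big(1+O(\log B)\big),\qquad|\hat a(\omega)|-1=\frac{\sigma^2}2(\omega_0^2-\omega^2)\big(1+O(\omega_0^2+\omega^2)\big). \tag{5.4}
$$

Let
$$
g(\omega):=e^{-i\vartheta(\omega)}\,c_{1/2+i\omega}\int F(v)e^{i\omega v}dv .
$$
By Lemma 5.1, $c\le g(0)\le C$, and $g$ has uniformly bounded derivatives of each order on $[-\omega_1,\omega_1]$. If $\omega_1$ is small enough, then $|g|\ge c$ there. Its argument is odd, so $\arg g(\omega)=b\omega+O(\omega^3)$ with $|b|\le C$.

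Put
$$
\ell:=\log(1/t),\qquad\varphi(\omega):=\omega\ell-\arg g(\omega),\qquad Z:=e^{-i\vartheta}\hat M .
$$
Multiplying (5.3) by $e^{-i\vartheta}$ gives $|\hat a|\bar Z-Z=t^{1/2}|g|e^{-i\varphi}$. Thus
$$
(|\hat a|-1)\operatorname{Re}Z=t^{1/2}|g|\cos\varphi,\qquad|\operatorname{Im}Z|\le Ct^{1/2}. \tag{5.5}
$$

The next lemma identifies the width $2\ell$ of the strip.

**Lemma 5.2.** *We have $\varphi(\omega_0)=\pi/2$. Consequently,*
$$
\ell=\frac\pi{2\omega_0}+b+O(\omega_0^2).
$$

*Proof.* By (5.5), $\cos\varphi(\omega_0)=0$. Also $\varphi(\omega_0)>0$, because $\ell\to\infty$. Suppose that $\varphi(\omega_0)\ge3\pi/2$. Then $\varphi(\omega)=\frac\pi2+\omega$ for some $\omega\in(0,\omega_0)$. At this point $0<|\hat a|-1\le B-1$, so (5.5) gives
$$
\operatorname{Re}Z(\omega)\le-\frac{c\,\omega t^{1/2}}{B-1}. \tag{5.6}
$$

On the other hand, $\operatorname{Re}Z(\omega)=\mathbf E[S^{1/2}\cos(\omega\log S-\vartheta)]$. Here $\frac\pi2=\omega(\ell+O(1))$ and $\vartheta=O(\omega)$. Since $\cos x\ge-(|x|-\frac\pi2)_+$,
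$$
\operatorname{Re}Z(\omega)\ge-\omega\,\mathbf E\big[S^{1/2}(|\log S|-\ell+C)_+\big].
$$
The inequality $\log x\le2x^{1/2}$, used separately for $y<1$ and $y\ge1$, shows that
$$
y^{1/2}(|\log y|-\ell+C)_+\le C't^{1/2}(1+y).
$$
As $\mathbf E(S)\le1$, we get $\operatorname{Re}Z(\omega)\ge-2C'\omega t^{1/2}$. This contradicts (5.6) when $B-1$ is small. $\square$

**Lemma 5.3.** *Let $I:=\int_{-\omega_1}^{\omega_1}|\hat M|^2d\omega$. As $B\downarrow1$,*
$$
I\sim\frac{\pi^2g(0)^2\,t}{\sigma^4\omega_0^3},
$$
*and the contribution to $I$ of any fixed region $\{|\omega|\ge\delta\}$ is $o(I)$. Moreover, the integral of $|\hat M|^2$ over any interval of length $\omega_1$ is at most $2I$.*

*Proof.* We have $\cos\varphi(\pm\omega_0)=0$ and $|\varphi'|\le C/\omega_0$. Hence (5.4) and (5.5) give $|\hat M(\omega)|\le Ct^{1/2}/(\omega_0^2+\omega^2)$ on $[-\omega_1,\omega_1]$. For fixed $v\ne\pm1$, they also give
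$$
\omega_0^2\,t^{-1/2}Z(\omega_0v)=\frac{g(0)}{\sigma^2}\,\frac{2\cos(\pi v/2)}{1-v^2}+o(1).
$$
The last fraction is the Fourier transform of $\mathbf 1_{\{|x|\le\pi/2\}}\cos x$, so its square has integral $\pi^2$. The first two claims follow by dominated convergence.

For the third, let $\zeta(\omega):=(1-|\omega|/\omega_1)_+$. Its Fourier transform is non-negative, and $|\hat M|^2$ is the Fourier transform of a finite positive measure. So, for every $\omega'$,
$$
\int|\hat M(\omega)|^2\zeta(\omega-\omega')\,d\omega\le\int|\hat M(\omega)|^2\zeta(\omega)\,d\omega\le I .
$$
Since $\zeta\ge\frac12$ on $[-\omega_1/2,\omega_1/2]$, the claim follows. $\square$

*Proof of Theorem 1.3.* Let $k(\omega):=2/[\pi(1+4\omega^2)]$. Then $\min\{1,x\}=\int x^{1/2+i\omega}k(\omega)\,d\omega$, and so
$$
\mathcal R=\int_{\mathbb R}\hat M^2\,\overline{\hat a}\,k\,d\omega .
$$
Fix $K\ge1$. On $[-K,K]$, (5.3) gives $\hat M^2\overline{\hat a}=|\hat M|^2+\hat M\overline{\hat D}$, and (5.2) gives $|\hat D|\le C_Kt^{1/2}$. Outside $[-K,K]$, we use $|\hat a|\le B$ and the last claim of Lemma 5.3. We obtain
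$$
\mathcal R=\int_{-K}^K|\hat M|^2k\,d\omega+O_K\big((tI)^{1/2}\big)+O(I/K). \tag{5.7}
$$
Since $t=o(I)$, a large fixed $K$ shows that $\mathcal R\asymp I$. Lemmas 5.2 and 5.3, together with (5.4), now give (1.6).

Assume next that $X\to X_c$ as in the theorem. By (1.5), $\hat a$ converges locally uniformly. Its limit has modulus less than $1$ away from $\omega=0$, by the assumption on $\log X_c$. So (5.3) gives $|\hat M|\le C_Kt^{1/2}$ for $\omega_1\le|\omega|\le K$.

Letting $B\downarrow1$ and then $K\to\infty$ in (5.7), we get $\mathcal R\sim k(0)I$. That is,
$$
\mathcal R\sim\frac{\pi\,g(0)^2e^{-b}}{2^{1/2}\,\sigma}\,(\log B)^{-3/2}\exp\Big(-\frac{\pi\sigma}{(8\log B)^{1/2}}\Big).
$$
The parameter $\sigma$ converges by (1.5). The next lemma completes the proof. $\square$

**Lemma 5.4.** *If $X\to X_c$ as in Theorem 1.3, then $g(0)^2e^{-b}$ converges to a positive constant that depends only on the law of $X_c$.*

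## 6. Appendix. Proof of Lemma 5.4

We use the following uniqueness result.

**Fact 6.1** (Alsmeyer, Biggins and Meiners [1]). *Let $(T_k)$ be a finite or infinite random sequence of positive numbers, not almost surely contained in $\{r^j:j\in\mathbb Z\}$ for any $r\ge1$. Put $m(s):=\mathbf E\sum_kT_k^s$. Assume that for some $\alpha>0$ we have $m(\alpha)=1<m(s)$ for all $s\in[0,\alpha)$, and that $m(s)<\infty$ for some $s\in[0,\alpha)$. Then, up to a multiplicative constant, there is at most one non-zero law on $[0,\infty)$ such that $Y$ has the law of $\sum_kT_kY_k$. Here the $Y_k$ are independent copies of $Y$, independent of $(T_k)$.*

The variables $S/t$ are tight, because $\mathbf E(S/t)^{s_1}=1$. Let $Y$ be a subsequential limit in law. Define $\Psi_Y$ and $\Phi_Y$ from $Y$ as in Section 5. Then $F(v)\to F_Y(v):=e^{v/2}\Phi_Y(e^{-v})$ for every $v$. By Lemma 5.1, the convergence is dominated and $Y$ is not identically zero.

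By (1.3) and (2.4), with $R$ independent of $X$,
$$
\Psi(u/t)=\mathbf E\big[X^{-1}(1-e^{-uXR/t})\big].
$$
Since $t\to0$, the variable $R/t$ converges in law to $Y/X_c'$, where $X'_c$ is an independent copy of $X_c$.

Fix $s\in(s_2,s_1)$. The integrand above is at most $X^{s-1}(uR/t)^s$. This is bounded in $L^p$ for some $p>1$, by (1.5) and because $\mathbf E(R^{s_1})=M(1-s_1)\le Ct^{s_1}$. We may thus pass to the limit:
$$
\Psi_Y(u)=\mathbf E\big[X_c^{-1}(1-e^{-uX_cY/X'_c})\big].
$$

This says that $Y$ has the law of $\sum_kT_kY_k$ with $T_k:=x_k/X'_{c,k}$. Here $(x_k)$ is Poisson of intensity $x^{-1}\mathbf P\{X_c\in dx\}$, and the $X'_{c,k}$ are independent copies of $X_c$. For these weights,
$$
m(s)=\mathbf E(X_c^{s-1})\,\mathbf E(X_c^{-s}).
$$
This equals $1$ at $s=\frac12$ and is finite at $s_1$. By the Cauchy–Schwarz inequality, it exceeds $1$ on $[0,\frac12)$. The assumption on $\log X_c$ gives the remaining hypothesis of Fact 6.1. Hence the law of $Y$ is determined by $X_c$ up to a multiplicative constant.

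By the definitions of $g$ and $b$, there is a numerical constant $c_*>0$ such that
$$
g(0)^2e^{-b}=c_*\,e^{\vartheta'(0)}\Big(\int F\Big)^2\exp\Big(-\frac{\int vF(v)\,dv}{\int F}\Big).
$$
The derivative $\vartheta'(0)$ converges by (1.5). Along our subsequence, the two integrals converge to those of $F_Y$.

Replacing $Y$ by $e^hY$ changes $F_Y(v)$ into $e^{h/2}F_Y(v-h)$, and this leaves the product of the last two factors unchanged. All subsequences therefore give the same positive limit. $\square$
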